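\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\bbX}{{\bf X}}
\newcommand{\bbY}{{\bf Y}}
\newcommand{\bbI}{{\bf I}}
\newcommand{\bbQ}{{\bf Q}}
\newcommand{\bba}{{\bf a}}
\newcommand{\bbb}{{\bf b}}
\newcommand{\bbe}{{\bf e}}
\newcommand{\bbr}{{\bf r}}
\newcommand{\bbv}{{\bf v}}
\newcommand{\bbx}{{\bf x}}

\begin{document}

\title[Circular law]{Circular law, Volumes and the Maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let an $n\times n$ matrix have independent and identically distributed
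complex entries with mean zero and variance $1/n$. We give a short,
self-contained proof that its empirical spectral distribution converges
almost surely to the uniform distribution on the unit disk. No density and
no higher moment is assumed. The characteristic polynomial is compared
directly with its second moment. A martingale handles all but about
$\log^2n$ rows, and the remaining rows are handled by moving the spectral
parameter slightly. The proof uses no singular value distribution, no
estimate of the smallest singular value and no Littlewood--Offord theory.
\end{abstract}

\maketitle

\section{Introduction}

Let $\{X_{jl}\}$, $j,l\ge1$, be independent and identically distributed
(i.i.d.) complex random variables with $EX_{11}=0$ and $E|X_{11}|^2=1$, and
put $\bbX=(X_{jl})_{j,l\le n}$. If $\lambda_1,\dots,\lambda_n$ are the
eigenvalues of $n^{-1/2}\bbX$, its empirical spectral distribution is the
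measure $\mu_n=n^{-1}\sum_j\delta_{\lambda_j}$, with distribution function
\[
\mu_n(x,y)=\frac1n\,\#\{j:\ Re(\lambda_j)\le x,\ Im(\lambda_j)\le y\}.
\]
The {\it circular law} says that $\mu_n$ tends to the uniform distribution
$\mu$ on the unit disk.

The complex Gaussian case goes back to Ginibre and Mehta (see the survey
\cite{bc}). Following Girko \cite{girko}, Bai \cite{bai} proved the law for
entries satisfying density and moment conditions. Pan and Zhou \cite{pz}
obtained almost sure convergence from a finite fourth moment alone. The moment
condition was weakened by G\"otze and Tikhomirov \cite{gt} and by Tao and Vu
\cite{tv08}, and Tao and Vu \cite{tv10} finally showed that finite variance
is enough.

For general entries one studies
\begin{equation}\label{un}
u_n(z)=\int\log|z-\lambda|\,d\mu_n(\lambda)
=\frac1n\log\big|\det(n^{-1/2}\bbX-z\bbI)\big|,
\end{equation}
which is minus the logarithmic potential of $\mu_n$. The difficulty is to bound
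$u_n$ from below. Three approaches are relevant here.

1. {\it Hermitization.} The determinant in (\ref{un}) is written as a product
of singular values. One finds their limiting distribution, identifies its
logarithmic integral, and shows that the small singular values are negligible.
If the entries may have atoms, almost sure convergence calls for a bound on
the smallest singular value with summable failure probability. In \cite{pz}
this comes from the arithmetic small ball estimates and nets of Rudelson and
Vershynin \cite{rv}. In \cite{tv08,tv10} it comes from inverse
Littlewood--Offord theory; see \cite{jain} for a combinatorial treatment. Bai
and Hu \cite{bh} proposed to cut out neighborhoods of the eigenvalues instead.
We could not verify the last step of that argument, since the distance to the
spectrum gives no dimension-free lower bound for singular values. (There is
also a version of \cite{bh} with J.~Cui, to which this comment does not refer.)

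2. {\it Incremental exposure.} Sah, Sahasrabudhe and Sawhney \cite{sss}
start from a large submatrix and follow a product of singular values while the
last rows and columns are revealed. This avoids nets and gives convergence in
probability for sparse matrices. The limiting singular value distribution and
structural information about near-kernel vectors are still needed.

3. {\it Second moment of the determinant.} The closest work to ours is that
of Han and Song \cite{hs}, who treat general variance profiles. They show that
the determinant has the exponential order given by its second moment, using a
fourth moment expansion, concentration of the logarithm, and a replacement of
the entry law. They assume a Dini condition on the concentration function of
the entries. This excludes atoms, so their theorem does not contain that
of \cite{pz}.

In this paper we also compare the determinant with its second moment, but by a
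different argument, which applies to every entry law.

\begin{theorem}\label{main}
Let $\{X_{jl}\}$ be i.i.d.\ complex random variables with $EX_{11}=0$ and
$E|X_{11}|^2=1$. Then, with probability one, $\mu_n$ converges weakly to $\mu$,
and $\mu_n(x,y)\to\mu(x,y)$ for all $x,y$.
\end{theorem}

\begin{remark}
Theorem \ref{main} contains the main theorem of \cite{pz}, where
$E|X_{11}|^4<\infty$ is also assumed. The statement is the one proved in
\cite{tv10}; the contribution here is the proof. Dropping the fourth moment
costs only one truncation, in Lemma \ref{quad}.
\end{remark}

Since $u_n$ is subharmonic, we do not need a lower bound at a prescribed
point. A lower bound at some nearby point, which may depend on the matrix, is
enough. Throughout the paper,
\[
k=\lceil\log^2n\rceil,\qquad m=n-k.
\]

\begin{theorem}\label{lower}
Under the assumptions of Theorem \ref{main}, fix $z\in\C$ and $\e>0$, and put
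$w_0=\sqrt n\,z$. Then
\[
\sum_{n}P\Big(\max_{|w-w_0|\le k^2}|\det(\bbX-w\bbI)|^2
<e^{-\e n}\,E|\det(\bbX-w_0\bbI)|^2\Big)<\infty .
\]
\end{theorem}

The determinant is the volume spanned by the rows. Each of the first $m$ rows
has $k$ free directions, and Chebyshev's inequality shows that it usually
contributes as much as expected. For each later row we try $k$ values of $w$,
supplied by the maximum principle. If all of them fail, a square block of $\bbX$
has $k$ approximate eigenvectors with distinct eigenvalues. These are linearly
independent, so failure imposes $k$ independent linear conditions on the new
row, and has probability exponentially small in $k$.

\begin{remark}
Several ingredients are known. Lemma \ref{odl} is a metric form of Odlyzko's
lemma \cite{odl}. Writing a random determinant as a product of distances, with
the last rows treated separately, is the method of \cite{tv06,tv10}. The
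expansion in Lemma \ref{moment} is classical, and its use as the scale of the
determinant appears in \cite{hs}. The use of subharmonicity in Section
\ref{circ} is a variant of an argument familiar for zeros of random
polynomials; see \cite{sz}. We have not found elsewhere the martingale argument
of Lemma \ref{first} or the moving spectral parameter of Lemma \ref{last}.
None of the results cited above is used in the proofs.
\end{remark}

Section \ref{det} proves Theorem \ref{lower}, and Section \ref{circ} deduces
Theorem \ref{main} from it. We write $\|\cdot\|$ for the Euclidean norm of a
vector and the spectral norm of a matrix.

\section{Lower bound for the determinant}\label{det}

\subsection{Small ball probability}

Since $X_{11}$ is not constant, there is $\delta\in(0,1)$ such that
\begin{equation}\label{delta}
\sup_{a\in\C}P(|X_{11}-a|\le\delta)\le1-\delta .
\end{equation}
Indeed, choose neighborhoods of two points of the support, at positive distance
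from each other. Both have positive probability, and a small disk misses one of
them. In the next two lemmas $\bbx=(x_1,\dots,x_n)^T$ consists of independent
copies of $X_{11}$, and $\bba\in\C^n$ is a fixed vector.

\begin{lemma}\label{odl}
If $\Pi$ is an orthogonal projection of rank $r$, then
\[
P\big(\|\Pi(\bbx-\bba)\|\le\delta n^{-1/2}\big)\le(1-\delta)^r .
\]
\end{lemma}

\begin{proof}
For $s=1,\dots,r$ in turn, choose a unit vector $\bbb_s$ in the range of $\Pi$
which vanishes at the coordinates $l_1,\dots,l_{s-1}$, and then an index $l_s$
at which its coordinate has modulus at least $n^{-1/2}$. The indices $l_s$ are
distinct, and the event in question implies
\[
|\bbb_s^*(\bbx-\bba)|\le\delta n^{-1/2},\qquad s=1,\dots,r.
\]
Reveal first the coordinates of $\bbx$ outside $\{l_1,\dots,l_r\}$, and then
$x_{l_r},\dots,x_{l_1}$ in this order. The $s$th inequality is decided when
$x_{l_s}$ is revealed, and it confines $x_{l_s}$ to a disk of radius at most
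$\delta$ determined by the coordinates revealed earlier. Now apply (\ref{delta})
$r$ times.
\end{proof}

\begin{lemma}\label{quad}
Let $\bbQ$ be a Hermitian matrix with $0\le\bbQ\le\bbI$ and $\tr\bbQ\ge k+1$,
and put $q=(\bbx-\bba)^*\bbQ(\bbx-\bba)$. Then, for $0<\e<1$,
\begin{equation}\label{two}
P\big(q<(1-\e)Eq\big)\le C/k,\qquad
P\big(q\le\delta^2n^{-2}\big)\le(1-\delta)^k,
\end{equation}
where $C$ depends only on $\e$ and the law of $X_{11}$.
\end{lemma}

\begin{proof}
We have $Eq=\tr\bbQ+\bba^*\bbQ\bba\ge k$. Choose $K$ with
$E\min(|X_{11}|^2,K)\ge1-\e/2$, and put
\[
q'=\sum_lQ_{ll}\min(|x_l|^2,K)+\sum_{l<l'}2Re(Q_{ll'}\bar x_lx_{l'})
-2Re(\bba^*\bbQ\bbx)+\bba^*\bbQ\bba .
\]
Then $q'\le q$ and $Eq'\ge(1-\e/2)Eq$. Within each of the two sums the terms
are uncorrelated. Hence the three random parts of $q'$ have variances at most
$K\sum_lQ_{ll}^2$, $2\tr\bbQ^2$ and $4\|\bbQ\bba\|^2$. As $\bbQ^2\le\bbQ$, this
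gives $\Var q'\le3(K+4)Eq$. By Chebyshev's inequality the first probability in
(\ref{two}) is at most $12(K+4)/(\e^2Eq)$.

The eigenvalues of $\bbQ$ below $1/n$ add up to at most $1$, so at least $k$
eigenvalues lie in $[1/n,1]$. Thus $\bbQ\ge\Pi/n$ for an orthogonal projection
$\Pi$ of rank $k$, and the second bound follows from Lemma \ref{odl}.
\end{proof}

\subsection{The first $m$ rows}

For the rest of this section $z$ is fixed, $w_0=\sqrt n\,z$, and $n$ is large.
Let $\bbx_j$ be the $j$th row of $\bbX$, written as a column, and let
$\bbr_j(w)=\bbx_j-w\bbe_j$ be the corresponding row of $\bbX-w\bbI$. Denote by
$V_j(w)$ the volume spanned by $\bbr_1(w),\dots,\bbr_j(w)$, that is, the square
root of their Gram determinant. Then $V_n(w)=|\det(\bbX-w\bbI)|$ and, with
$V_0=1$,
\begin{equation}\label{base}
V_j(w)=V_{j-1}(w)\,\dist\big(\bbr_j(w),\
\operatorname{span}\{\bbr_l(w):l<j\}\big).
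\end{equation}
The volume does not depend on the order of the vectors. It is at most the
product of their lengths, so $V_j(w)^2$ is integrable.

\begin{lemma}\label{first}
For $0<\e<1/2$,
\[
\sum_nP\big(V_m(w_0)^2<e^{-6\e n}EV_m(w_0)^2\big)<\infty .
\]
\end{lemma}

\begin{proof}
We omit the argument $w_0$. Let $\F_j$ be the $\sigma$-field generated by the
first $j$ rows, and let $M_j=E(V_m^2|\F_j)$, so that $M_0=EV_m^2$ and
$M_m=V_m^2$.

Fix $1\le j\le m$. Let $G$ be the squared volume spanned by the $m-1$ vectors
$\bbr_l$, $l\le m$, $l\ne j$. Let $\Pi$ be the projection onto the orthogonal
complement of their span; its rank is at least $k+1$. Then
$V_m^2=G\,\bbr_j^*\Pi\bbr_j$, and neither $G$ nor $\Pi$ involves row $j$. Put
\[
g=E(G|\F_{j-1}),\qquad \bbQ=g^{-1}E(G\,\Pi|\F_{j-1}),\qquad
q=\bbr_j^*\bbQ\bbr_j,
\]
with $\bbQ=\bbI$ where $g=0$. The matrix $\bbQ$ is $\F_{j-1}$-measurable. Being
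a weighted average of projections of rank at least $k+1$, it satisfies
$0\le\bbQ\le\bbI$ and $\tr\bbQ\ge k+1$. By independence of the rows, $M_j=gq$
and $M_{j-1}=gE(q|\F_{j-1})$. Therefore
\[
M_j=\rho_jM_{j-1},\qquad\text{where}\quad\rho_j=\frac{q}{E(q|\F_{j-1})} .
\]
Apply Lemma \ref{quad} conditionally on $\F_{j-1}$, with $\bba=w_0\bbe_j$.
Since $E(q|\F_{j-1})\le n+|w_0|^2\le\delta^2n^2$ for large $n$, we get
\[
P(\rho_j<1-\e\,|\,\F_{j-1})\le C/k,\qquad P(\rho_j<n^{-4})\le(1-\delta)^k .
\]

Let $N$ be the number of $j\le m$ with $\rho_j<1-\e$. Successive conditioning
gives $E2^N\le(1+C/k)^m\le e^{Cn/k}$. Hence, outside an event of probability
at most
\[
e^{Cn/k}\,2^{-\e n/\log n}+n(1-\delta)^k,
\]
we have $N\le\e n/\log n$ and $\rho_j\ge n^{-4}$ for all $j$. This bound is
summable because $k\ge\log^2n$. Outside the exceptional event,
\[
M_m=M_0\prod_{j\le m}\rho_j\ge M_0(1-\e)^nn^{-4N}\ge M_0e^{-6\e n}.\qedhere
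\]
\end{proof}

\subsection{The last $k$ rows}

Eigenvectors for distinct eigenvalues are linearly independent. We need a
quantitative form of this fact.

\begin{lemma}\label{indep}
Let $\bbY$ be a square matrix and $L\ge1$. Let $w_1,\dots,w_k\in\C$ satisfy
$\|\bbY-w_i\bbI\|\le L$, and $1\le|w_i-w_l|\le L$ for $i\ne l$. Suppose that
$\bbv_1,\dots,\bbv_k$ are unit vectors with $\|(\bbY-w_i\bbI)\bbv_i\|\le\eta$,
where $2k^2L^k\eta\le1$. Then, for all $c_1,\dots,c_k\in\C$,
\[
\max_i|c_i|\le2L^k\Big\|\sum_sc_s\bbv_s\Big\| .
\]
\end{lemma}

\begin{proof}
We may assume $\max_s|c_s|=|c_i|=1$. Let $f(t)=\prod_{l\ne i}(t-w_l)$. Then
$\|f(\bbY)\|\le L^k$, $|f(w_i)|\ge1$, and $f(w_s)=0$ for $s\ne i$. Replacing the
commuting factors $\bbY-w_l\bbI$ of $f(\bbY)$ by $(w_s-w_l)\bbI$ one at a time,
we find $\|f(\bbY)\bbv_s-f(w_s)\bbv_s\|\le kL^k\eta$ for every $s$. Thus
\[
L^k\Big\|\sum_sc_s\bbv_s\Big\|\ge\Big\|f(\bbY)\sum_sc_s\bbv_s\Big\|
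\ge|f(w_i)|-k^2L^k\eta\ge\frac12.\qedhere
\]
\end{proof}

We now allow the spectral parameter to move a distance $k$ with each new row.
For $m\le j\le n$ define
\[
W_j=\max\{V_j(w):\ |w-w_0|\le(j-m)k\}.
\]

\begin{lemma}\label{last}
For all large $n$ and all $m<j\le n$,
\[
P\big(W_j<n^{-3k}W_{j-1}\ \text{and}\ \|\bbX\|\le n^2\big)\le(1-\delta)^k .
\]
\end{lemma}

\begin{proof}
Put $\eta=n^{-3k}$ and $L=2n^2$. Fix the values of the first $j-1$ rows, and
let $w'$ be a point at which the maximum $W_{j-1}$ is attained. By the
Cauchy--Binet formula, $V_{j-1}(w)^2$ is a sum of squared moduli of polynomials
in $w$, so it obeys the maximum principle. Hence for $i=1,\dots,k$ there is a
point $w_i$ with
\[
|w_i-w'|=i,\qquad V_{j-1}(w_i)\ge W_{j-1}.
\]
These points lie in the disk that defines $W_j$, and $1\le|w_i-w_l|\le2k$ for
$i\ne l$. For each $i$ choose a unit vector $\bbv_i$, supported on the first $j$
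coordinates, such that
\begin{equation}\label{kernel}
\bbr_l(w_i)^T\bbv_i=0,\qquad l=1,\dots,j-1 .
\end{equation}
This is possible because (\ref{kernel}) consists of $j-1$ homogeneous equations
in $j$ unknowns. The points $w_i$ and the vectors $\bbv_i$ depend only on the
rows that have been fixed.

By (\ref{base}) and (\ref{kernel}),
\[
W_j\ge V_j(w_i)\ge W_{j-1}\,|\bbr_j(w_i)^T\bbv_i|,\qquad i=1,\dots,k.
\]
For $\bbx\in\C^n$ let $\bbY(\bbx)$ be the upper left $j\times j$ block of $\bbX$
when row $j$ takes the value $\bbx$. The event in the lemma then forces $\bbx_j$
to lie in
\[
A=\big\{\bbx\in\C^n:\ \|\bbY(\bbx)\|\le n^2,\ \
|(\bbx-w_i\bbe_j)^T\bbv_i|\le\eta\ \text{ for }i=1,\dots,k\big\}.
\]

If $A$ is empty we are done. Otherwise fix $\bba\in A$. Regard the $\bbv_i$ as
vectors in $\C^j$. By (\ref{kernel}), only the last coordinate of
$(\bbY(\bba)-w_i\bbI)\bbv_i$ can be nonzero, and its modulus is at most $\eta$.
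For large $n$ we have $|w_i|\le n^2$ and $2k^2L^k\eta=2k^2(2/n)^k\le1$, so Lemma
\ref{indep} applies to $\bbY(\bba)$. It shows that the $\bbv_i$ are linearly
independent, and that every unit vector $\bbv=\sum_ic_i\bbv_i$ in their span has
$\max_i|c_i|\le2L^k$.

Any $\bbx\in A$ satisfies $|(\bbx-\bba)^T\bbv_i|\le2\eta$ for all $i$. For every
such $\bbv$ and large $n$ it follows that
\[
|(\bbx-\bba)^T\bbv|\le4kL^k\eta=4k(2/n)^k\le\delta n^{-1/2}.
\]
In other words, $\|\Pi(\bbx-\bba)\|\le\delta n^{-1/2}$ for all $\bbx\in A$, where
$\Pi$ is the rank $k$ projection onto the span of
$\bar\bbv_1,\dots,\bar\bbv_k$. Lemma \ref{odl} gives
$P(\bbx_j\in A)\le(1-\delta)^k$. Integrating over the first $j-1$ rows completes
the proof.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}

By Markov's inequality,
\[
P(\|\bbX\|>n^2)\le n^{-4}E\tr\bbX\bbX^*=n^{-2}.
\]
So Lemma \ref{last} shows that $W_n\ge n^{-3k^2}V_m(w_0)$ outside an event of
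probability at most $n^{-2}+k(1-\delta)^k$, which is summable. Also
$V_n\le V_m\prod_{j>m}\|\bbr_j\|$ by (\ref{base}), and independence of the rows
gives
\[
EV_n(w_0)^2\le(n+|w_0|^2)^k\,EV_m(w_0)^2 .
\]
Combine these facts with Lemma \ref{first}. For $0<\e<1/2$ and large $n$,
outside events with summable probabilities,
\[
W_n^2\ge n^{-6k^2}e^{-6\e n}(n+|w_0|^2)^{-k}\,EV_n(w_0)^2
\ge e^{-7\e n}EV_n(w_0)^2,
\]
since $k^2\log n=o(n)$. As $W_n=\max_{|w-w_0|\le k^2}|\det(\bbX-w\bbI)|$ and
$\e$ is arbitrary, the theorem follows. \qed

\section{Convergence of the potentials and the circular law}\label{circ}

The mean of $\log|z-\lambda|$ over the circle $|\lambda|=r$ equals
$\log\max(|z|,r)$. Integrating in $r$, we obtain
\[
u(z):=\int\log|z-\lambda|\,d\mu(\lambda)=
\begin{cases}(|z|^2-1)/2&\text{if }|z|\le1,\\
\log|z|&\text{if }|z|>1.\end{cases}
\]
This function is Lipschitz with constant $1$. The next computation is the only
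place where the particular form of the limit enters.

\begin{lemma}\label{moment}
For all $n\ge1$ and $z\in\C$,
\[
\frac1{n+1}\le Ee^{2n(u_n(z)-u(z))}\le3n .
\]
\end{lemma}

\begin{proof}
We have
\[
\det(\bbX-w\bbI)=\sum_{S\subset\{1,\dots,n\}}(-w)^{n-|S|}
\sum_{\sigma}\operatorname{sgn}(\sigma)\prod_{j\in S}X_{j\sigma(j)},
\]
where $\sigma$ runs over the permutations of $S$. Different pairs $(S,\sigma)$
use different sets of entries, so the products are orthonormal in $L^2(P)$.
There are $n!/l!$ pairs with $|S|=n-l$. Taking $w=\sqrt n\,z$ and $t=n|z|^2$,
we get
\[
Ee^{2nu_n(z)}=\frac{n!}{n^n}\sum_{l=0}^n\frac{t^l}{l!}.
\]
If $|z|>1$, the largest of these $n+1$ terms is the last, which contributes
$|z|^{2n}=e^{2nu(z)}$. If $|z|\le1$, then $e^{2nu(z)}=e^{t-n}$, and the
expectation in the lemma equals
\[
\frac{n!\,e^n}{n^n}\,P(Z\le n),
\]
where $Z$ is Poisson with mean $t\le n$. The first factor lies in $[1,en]$, and
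the second lies in $[1/(n+1),1]$ by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $dA$ for Lebesgue measure on $\C$. For a positive integer $R$ let
$T_R=[-R,R]^2\subset\C$. By Lemma \ref{moment}, Markov's inequality and the
Borel--Cantelli lemma, almost surely the average of $e^{2n(u_n-u)}$ over $T_R$
is at most $n^3$ for all large $n$. By Jensen's inequality, the average of
$(u_n-u)^+$ over $T_R$ is then at most $(2n)^{-1}\log(1+n^3)$. So, almost surely,
\begin{equation}\label{up}
\int_{T_R}(u_n-u)^+\,dA\to0\qquad\text{for every }R.
\end{equation}
Next, let $z_n$ maximize $u_n$ on the closed disk with center $z$ and radius
$k^2/\sqrt n$. Theorem \ref{lower}, Lemma \ref{moment} and the Borel--Cantelli
lemma show that, almost surely, for every $z$ with rational coordinates,
\begin{equation}\label{down}
z_n\to z\qquad\text{and}\qquad\liminf_{n\to\infty}u_n(z_n)\ge u(z).
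\end{equation}

Fix an outcome for which (\ref{up}) and (\ref{down}) hold. Let $h$ be the
reciprocal of a positive integer, and divide $T_R$ into $(2R/h)^2$ squares of
side $h$. Let $T$ be one of them, with center $z$, and let $B_n$ be the disk
with center $z_n$ and radius $h$. For large $n$ we have
$T\subset B_n\subset T_{R+1}$. The function $u_n$ is subharmonic, so its average
over $B_n$ is at least $u_n(z_n)$. On the other hand, $u\le u(z_n)+h$ on $B_n$.
By (\ref{down}),
\[
\int_{B_n}(u-u_n)\,dA\le\pi h^2\big(u(z_n)+h-u_n(z_n)\big)\le\pi h^3+o(1).
\]
Since $|u_n-u|=(u-u_n)+2(u_n-u)^+$, this and (\ref{up}) give
\[
\limsup_{n\to\infty}\int_T|u_n-u|\,dA
\le\limsup_{n\to\infty}\int_{B_n}|u_n-u|\,dA\le\pi h^3 .
\]
Summing over the squares yields $\limsup_n\int_{T_R}|u_n-u|\,dA\le4\pi R^2h$.
Letting $h\to0$, we conclude that $u_n\to u$ in $L^1(T_R)$ for every $R$.

Finally, $\Delta\log|z|=2\pi\delta_0$ in the sense of distributions. Hence, for
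every smooth compactly supported function $\varphi$,
\[
\int\varphi\,d\mu_n-\int\varphi\,d\mu
=\frac1{2\pi}\int(u_n-u)\,\Delta\varphi\,dA\to0 .
\]
As $\mu_n$ and $\mu$ are probability measures, $\mu_n\to\mu$ weakly. The
distribution function of $\mu$ is continuous, so $\mu_n(x,y)\to\mu(x,y)$ for
all $x,y$.
\end{proof}

\end{document}
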